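\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{prob}[thm]{Problem}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}\newcommand{\E}{\mathbb E}\newcommand{\A}{\mathbb A}
\newcommand{\N}{\mathcal N}\newcommand{\Z}{\mathcal Z}\newcommand{\B}{\mathcal B}
\newcommand{\m}{\mathfrak m}\newcommand{\w}{\mathfrak w}\newcommand{\s}{\mathfrak s}
\newcommand{\one}{\mathbf 1}\newcommand{\ep}{\varepsilon}\newcommand{\ol}{\overline}
\newcommand{\wt}{\widetilde}\newcommand{\bdy}{\partial}
\newcommand{\Leb}{\operatorname{Leb}}

\title{Existence and uniqueness of the boundary length measure\\
for Liouville quantum gravity metric balls}
\author{Claude}
\date{Autonomous unpublished manuscript}
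\begin{document}
\maketitle

\begin{abstract}
For every $\gamma\in(0,2)$ we construct a natural length measure on the boundaries of filled metric balls in $\gamma$-Liouville quantum gravity. This answers a question of Gwynne and Miller. Such a length was previously available only for $\gamma=\sqrt{8/3}$. We show that, up to a constant factor, the union of all these boundaries carries exactly one measure which is local, scales under addition of a constant to the field, and is invariant under coordinate changes. Its slices are the boundary lengths. They are finite, have no atoms, and have full support.

The measure belongs to a one-parameter family, which also contains a natural Euclidean length. One convex function gives the scaling exponents of the family and both the quantum and the Euclidean Hausdorff dimension of a filled ball boundary. The proofs use no exact solvability, and we do not compute these dimensions explicitly.
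\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Overview}

Let $\gamma\in(0,2)$ and let $h$ be a whole-plane Gaussian free field (GFF). The associated $\gamma$-Liouville quantum gravity (LQG) surface has an area measure~\cite{DS} and a metric $D=D_h$~\cite{DDDF,GM}. The latter is a boundedly compact length metric which induces the Euclidean topology, and its internal metric $D(\cdot,\cdot\,;U)$ on an open set $U$ is determined by $h|_U$. Write $d_\gamma$ for its Hausdorff dimension and put
\[
\xi=\gamma/d_\gamma,\qquad Q=2/\gamma+\gamma/2 .
\]
Adding a continuous function $f$ to $h$ multiplies the length element by $e^{\xi f}$, and we have $D_h(z+\rho\,\cdot,z+\rho\,\cdot)=D_{h(z+\rho\cdot)+Q\log\rho}$.

The \emph{filled metric ball} $\B_r^\bullet(p)$ consists of the closed $D$-ball of radius $r$ about $p$ and the bounded components of its complement. When $\gamma=\sqrt{8/3}$, the curve $\bdy\B^\bullet_r(p)$ has a natural length. It is the basic state variable of the metric exploration of the Brownian map, and it is central to the identification of that space with $\sqrt{8/3}$-LQG~\cite{LG,MSa,MSb}. One can define it either through Brownian surfaces, or by using that the field near the curve looks like a free-boundary GFF. Neither description is expected to hold for other values of $\gamma$. Gwynne and Miller therefore asked whether a natural boundary length exists in general~\cite[Problem 7.4]{GM}. We show that it does.

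\begin{thm}[Boundary length]\label{thm-length}
For each $\gamma\in(0,2)$ there are a number $\Delta\in(2,d_\gamma]$ and a Borel measure $\m_h$ on $\C$, locally determined by $h$, with the following property. For each fixed $p\in\C$, almost surely, for Lebesgue-a.e.\ $r>0$ the weak limit
\begin{equation}\label{eq-length}
L_r=\lim_{\delta\to0}\frac1{2\delta}\,\m_h\big|_{\bigcup_{|r'-r|<\delta}\bdy\B^\bullet_{r'}(p)}
\end{equation}
exists and is a finite non-atomic measure whose support is $\bdy\B_r^\bullet(p)$. Adding a constant $c$ to $h$ multiplies radii by $e^{\xi c}$ and these lengths by $e^{\xi(\Delta-1)c}$. For a.e.\ $r$, the number $\Delta-1$ is the $D$-Hausdorff dimension of every arc of $\bdy\B_r^\bullet(p)$.
\end{thm}

The measure $\m_h$ does not depend on $p$. We will see that a short list of axioms determines it up to a constant factor, and this is the sense in which $L_r$ is natural.

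Let us compare with earlier work. The dimensions of the \emph{whole} boundary of a metric ball were computed in~\cite{Gw,GPS}. Gwynne, Pfeffer and Sheffield~\cite{GPS} showed that the outer boundary and the \emph{metric net} $\bigcup_r\bdy\B_r^\bullet(p)$ have deterministic dimensions, and that the outer boundary has smaller dimension than the whole boundary. Bhatia, Gwynne and Harper~\cite{BGH} proved lower bounds for the dimension of the net; in particular its $D$-dimension exceeds $2$. These works do not construct a measure. Axiomatic characterizations of natural measures are known for fractals built from SLE and CLE~\cite{CL,MSch}, where exact exponents and Markov properties are available.

We should say plainly what is not achieved here. We do not find the value of $\Delta$, nor that of $d_\gamma$, which is the main problem left open by~\cite{GM}. Our results supply a missing object within the theory of that paper, and are narrower in scope than the construction of the metric itself.

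\subsection{Axiomatic characterization}\label{sec-axioms}

Write $B_\rho(z)$ for the open Euclidean disk and $B_\rho=B_\rho(0)$. Let $U\subset\C$ be open and connected, let $p\in U$, and put $u=D(p,\cdot\,;U)$. An \emph{exit path} is a path in $U$ which ends outside a prescribed compact set $K\subset U$. The \emph{net} $N(p,U)$ is the set of $x\in U$ such that, for every $\delta>0$ and every $K$, there is an exit path from $x$ along which $u>u(x)-\delta$. For all but countably many $r$ we have $N(p,\C)\cap\{u=r\}=\bdy\B_r^\bullet(p)$; see Lemma~\ref{lem-net}.

To treat all centers at once, set
\[
\N^{z,\rho}=B_\rho(z)\cap\bigcup_{p\in\bdy B_{2\rho}(z)}N\big(p,B_{3\rho}(z)\big),\qquad \N=\N^{0,1}.
\]
The set $\N^{z,\rho}$ is determined by $h|_{B_{3\rho}(z)}$. The union $\N^*$ of these sets over rational $(z,\rho)$ contains $N(p,U)\setminus\{p\}$ for every $p$ and $U$ (Lemma~\ref{lem-net} again). A subscript, as in $\N_h$, specifies the field.

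A \emph{net measure with exponents $(s,t)\in\mathbb R^2$} is a map $h\mapsto\m_h$ into Borel measures on $\C$ for which the following hold almost surely, for every choice of the additive constant of the whole-plane GFF $h$.
\begin{enumerate}[I.]
\item \textbf{Support.} The measure $\m_h$ is carried by $\N^*$. If the average of $h$ over $\bdy B_8$ is zero, then $0<\E[\m_h(\N)]<\infty$.
\item \textbf{Locality.} For each $(z,\rho)$, the restriction of $\m_h$ to $\N^{z,\rho}$ is a fixed measurable function of $h|_{B_{3\rho}(z)}$.
\item \textbf{Weyl scaling.} For constants $c$, we have $\m_{h+c}=e^{\xi sc}\,\m_h$.
\item \textbf{Coordinate change.} For each $(z,\rho)$, we have $\m_h(z+\rho\,\cdot)=\rho^t\,\m_{h(z+\rho\cdot)+Q\log\rho}$.
\end{enumerate}
The case $t=0$ is that of a measure intrinsic to the quantum surface.

From now on $h$ is normalized by $h_8(0)=0$, where $h_r(z)$ denotes the circle average. Put
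\[
\s(z,\rho)=\rho^{\xi Q}e^{\xi h_{8\rho}(z)},
\]
the typical size of $D$-distances across $B_\rho(z)$. For $z\in\ol{B_1}$ and $\rho\le1/10$, let $E(z,\rho)$ be the event that $N(p,B_3)$ meets $\ol{B_{8\rho}(z)}$ for some $p\in\bdy B_2$. Define
\begin{equation}\label{eq-pressure}
a(\rho,s)=\rho^{-2}\int_{B_1}\E\big[\one_{E(z,\rho)}\s(z,\rho)^s\big]\,dz,\qquad
\Psi(s)=\limsup_{\rho\to0}\frac{\log a(\rho,s)}{\log\rho^{-1}} .
\end{equation}

\begin{thm}[Existence and uniqueness]\label{thm-main}
The function $\Psi$ is convex. It has a unique zero $\Delta$ in $[0,d_\gamma]$, and $\Delta>2$. For $s\in[1,\Delta]$, a net measure with exponents $(s,t)$ exists if and only if $t=\Psi(s)$, and it is unique up to a deterministic factor. A net measure with $t=0$ exists if and only if $s=\Delta$.
\end{thm}

\begin{thm}[Slices and dimensions]\label{thm-slices}
Let $s\in[1,\Delta]$, let $\m$ be the net measure with exponents $(s,\Psi(s))$, and fix $p\in\C$. Almost surely, $\m|_{N(p,\C)\setminus\{p\}}=\int_0^\infty L_r\,dr$, where for a.e.\ $r$ the measure $L_r$ is given by~\eqref{eq-length}, is finite and non-atomic, and has support $\bdy\B_r^\bullet(p)$. For a.e.\ $r$, each arc of $\bdy\B_r^\bullet(p)$ has $D$-Hausdorff dimension $\Delta-1$ and Euclidean Hausdorff dimension $\Psi(1)$. The net has $D$-Hausdorff dimension $\Delta$.
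\end{thm}

Theorem~\ref{thm-length} is the case $s=\Delta$. For $s=1$, adding a constant to $h$ changes the radius of a given ball but not the measure on its boundary. So this case gives a natural Euclidean length, of dimension $\Psi(1)$. Rotational invariance follows from uniqueness, since a rotated net measure is again a net measure and has the same value of $\E[\m_h(\N)]$.

\subsection{Weak net measures}

Our construction first produces an object which satisfies weaker axioms. Write
\[
h^{z,\rho}=h(z+\rho\,\cdot)-h_{8\rho}(z).
\]
This field has the law of $h$, and $D_h(z+\rho\,\cdot,z+\rho\,\cdot)=\s(z,\rho)D_{h^{z,\rho}}$.

\begin{defn}\label{def-weak}
A \emph{weak net measure with exponents $(s,t)$} is a finite measure $\w_h$ carried by $\N$, given by a measurable function of $h|_{B_3}$, such that $\w_{h+c}=e^{\xi sc}\w_h$, $\;0<\E[\w_h(B_1)]<\infty$, and the following holds. Define
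\[
\w_h^{z,\rho}(z+\rho\,\cdot)=\rho^t\,\s(z,\rho)^s\,\w_{h^{z,\rho}} .
\]
Fix disks $B_{r_i}(z_i)$ for $0\le i\le k$, an open set $V$ contained in all of them, and $f_1,\dots,f_k\in C_c^\infty(\C)$ which vanish on $V$. Then almost surely
\begin{equation}\label{eq-subadd}
\N_h^{z_0,r_0}\cap V\subset\bigcup_{i=1}^k\N_{h+f_i}^{z_i,r_i}\quad\Longrightarrow\quad
\w_h^{z_0,r_0}\le\sum_{i=1}^k\w_{h+f_i}^{z_i,r_i}\ \text{ on }V .
\end{equation}
\end{defn}

If $\m$ is a net measure, then $\m_{h+f}=\m_h$ on any open set where $f$ vanishes, by Axiom~II. Hence $\m|_\N$ is a weak net measure.

\subsection{Outline}

The main obstacle is that lying on a net is a rare and non-local event, whose exponent is unknown. A point $x$ must be reached by a geodesic from $p$, and must also be joined to infinity outside the ball of radius $D(p,x)$. The second condition has no margin near $x$, so approximate control of distances is not enough.

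\medskip\noindent\textbf{Section~\ref{sec-surgery}: surgery.}
Suppose a ball arrives at a small disk. We add a bump function in an annulus so that the net of this ball contains a prescribed piece of a net inside the disk. The bump function consists of a fast tube through a slow wall, as in~\cite[Section 5]{GM}. The strong confluence theorem of Bhatia and Kavvadias~\cite{BK} turns the resulting approximate identities between distances into exact ones.

\medskip\noindent\textbf{Section~\ref{sec-unique}: uniqueness.}
The surgery shows that two weak net measures with the same exponents are comparable. Subtracting the optimal multiple of one net measure from another gives uniqueness. This last device is the one used in~\cite{BBKT} for Dirichlet forms.

\medskip\noindent\textbf{Section~\ref{sec-exist}: existence.}
We average approximate Minkowski contents over scales with slowly varying weights, following Patterson~\cite{Pat}. Gaussian hypercontractivity gives a reverse H\"older inequality for the averages, so a limit exists and is non-zero. No up-to-constants one-point estimate is needed.

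\medskip\noindent\textbf{Section~\ref{sec-slice}: slices.}
A transversality estimate in the manner of Marstrand~\cite[Chapters 9--10]{Mat} shows that the measure can be sliced. A second use of the surgery shows that the slices have full support. Section~\ref{sec-open} lists open problems.

\section{Preliminaries}

\subsection{Notation}

We write $\A_{a,b}(z)=B_b(z)\setminus\ol{B_a(z)}$ and $\A_{a,b}=\A_{a,b}(0)$. Let $\rho_k=8^{-k}$ and $\Z_k=\frac{\rho_k}2\mathbb Z^2$. Lengths and geodesics refer to $D$ unless we say otherwise. All $\sigma$-algebras are complete. Constants $C$ may change from line to line.

We have $\E[\s(z,\rho)^{Q/\xi}]\asymp\rho^{Q^2/2}$ for $z$ in a bounded set, and $Q>2$. So there is $c_0\in(0,1)$ such that
\begin{equation}\label{eq-thick}
\E\big[\s(z,\rho)^s\,;\ \s(z,\rho)>\rho^{c_0}\big]\le C\rho^{2+c_0},\qquad 0\le s\le Q/\xi .
\end{equation}
In particular, a.s.\ $\s(z,\rho_k)\to0$ as $k\to\infty$, uniformly over $z\in\Z_k\cap B_2$.

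\subsection{Local independence for the GFF}

We use two standard facts. First, for $f\in C_c^\infty(B_8)$ and $F\ge0$,
\begin{equation}\label{eq-CM}
\E\big[F(h+f)\,e^{-(h,f)_\nabla-\frac12(f,f)_\nabla}\big]=\E[F(h)].
\end{equation}
Second, the conditional law of $h|_{B_4}$ given $h|_{\C\setminus\ol{B_4}}$ depends only on $h|_{\A_{4,5}}$, and the conditional law of $h|_{B_3}$ is a.s.\ equivalent to its marginal law.

\begin{lem}\label{lem-hyper}
Let $q>1$ and $m<\infty$. For all large $R$ the following holds whenever $B_{8R\rho}(z)\subset B_8$. Let $F\ge0$ be a function of $h^{z,\rho}|_{B_8}$ and let $\mathcal G=\sigma(h|_{\C\setminus B_{8R\rho}(z)})$. Then $\|\E[F\,|\,\mathcal G]\|_m\le\|F\|_q$, and the lognormal variable $\s(z,\rho)/\s(z,R\rho)$ is independent of $\sigma(F)\vee\mathcal G$. If $F'\ge0$ is a function of $h^{z',\rho}|_{B_8}$ and $|z-z'|\ge16R\rho$, then $\E[FF']\le\|F\|_q\|F'\|_q$.
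\end{lem}
\begin{proof}
Let $\nu$ be a signed measure of mass zero and finite energy on $\ol{B_{8\rho}(z)}$. The variable $\E[(h,\nu)\,|\,\mathcal G]$ is the pairing of $\nu$ with the harmonic extension of $h$ from $\bdy B_{8R\rho}(z)$. Its variance is
\[
\sum_{n\ge1}n^{-1}(8R\rho)^{-2n}\Big|\int(w-z)^n\,d\nu(w)\Big|^2 .
\]
With $R=1$ this sum is at most $\operatorname{Var}(h,\nu)$. So the two Gaussian spaces have maximal correlation at most $1/R$, and the first claim is Nelson's hypercontractivity theorem~\cite[Chapter 5]{Jan}. The variable $h_{8\rho}(z)-h_{8R\rho}(z)$ is uncorrelated with both spaces. The last claim follows from the first and H\"older's inequality, with $m=q/(q-1)$.
\end{proof}

\begin{lem}[Good scales]\label{lem-good}
There is $\mathbf p<1$ with the following property. Let $G$ be an event of probability at least $\mathbf p$ which is determined by $h|_{\A_{3,9}}$. Call $(z,k)$ \emph{good} if $G$ occurs for $h^{z,\rho_k}$. Then a.s., for all large $n$ and all $x\in B_1$, there are at least $n/2$ values of $k\in(n,2n]$ such that $x\in B_{\rho_k}(z)$ for some good $(z,k)$ with $z\in\Z_k$.
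\end{lem}
\begin{proof}
We use~\cite[Lemma 2.6]{GM}. It concerns events determined by the field, modulo constants, in nested annuli $\A_{s_1r_k,s_2r_k}(w)$ with $r_{k+1}/r_k\le s_1<s_2<1$. Given $b>0$, if each event has probability close enough to $1$, then fewer than half of the first $n$ occur with probability $O(e^{-bn})$.

For $w\in\Z_{2n}\cap B_2$, let $z_k$ be a point of $\Z_k$ nearest to $w$. The goodness of $(z_k,k)$ is determined by the field in $\A_{2\rho_k,10\rho_k}(w)$, modulo constants. Take $b=10$ and a union bound over the $O(8^{4n})$ points $w$, and apply the Borel--Cantelli lemma. If $w$ is nearest to $x$, then $x\in B_{\rho_k}(z_k)$ for every $k\le2n$.
\end{proof}

\subsection{Estimates and confluence}

Let $K_1,K_2$ be disjoint, connected, compact subsets of a connected open set $U$ which are not singletons. By~\cite[Proposition 3.1]{DFGPS}, $D(K_1,K_2;U)$ has finite moments of all positive and negative orders. Concatenating finitely many crossings shows that
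\[
\Lambda=\inf\{\text{length of a loop in $\A_{6,7}$ which surrounds $0$}\}
\]
has finite moments of all positive orders. We also need the following consequence of~\cite[Theorem 2]{BK}.

\begin{thm}[Strong confluence~\cite{BK}]\label{thm-conf}
Almost surely, whenever geodesics $P_n$ converge uniformly to a geodesic $P$, each compact arc in the interior of $P$ is contained in $P_n$ for all large $n$.
\end{thm}

\subsection{Basic properties of nets}

Let $u=D(p,\cdot\,;U)$ and let $K\subset U$ be a closed disk with $p\notin\operatorname{int}K$. For each $x\in K$ there is a path in $K$ from $\bdy K$ to $x$ along which $u$ increases at unit speed. To see this, take a limit of the final segments of nearly minimizing paths. We call such a path a \emph{backward geodesic} for $u$.

\begin{lem}\label{lem-net}
\begin{enumerate}[(i)]
\item The set $\{(p,x):x\in N(p,U)\}$ is closed in $U\times U$.
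\item If $B_{3\rho}(z)\subset U$ and $p\notin B_{2\rho}(z)$, then each point of $N(p,U)\cap\ol{B_{2\rho}(z)}$ lies in $N(p',B_{3\rho}(z))$ for some $p'\in\bdy B_{2\rho}(z)$.
\item If $K\subset U$ is a closed disk and $p\notin K$, then whether $N(p,U)$ meets $K$ is determined by the internal metric on $U\setminus K$. So $E(z,\rho)$ is determined by $h$ outside $\ol{B_{8\rho}(z)}$.
\item Suppose $\ol{B_7}\subset U$, $p\notin\ol{B_7}$ and $x\in N(p,U)\cap B_1$. Then $u(x)\le\min_{\ol{B_5}}u+\Lambda$. The union of the sets $N(p,U)\cap B_1$ over such $(p,U)$ has $D$-diameter at most $3\Lambda$.
\item For $U=\C$, we have $\bdy\B_r^\bullet(p)\subset N(p,\C)\cap\{u=r\}$, with equality for all but countably many $r$.
\item With positive probability, $N(2,B_3)$ meets $B_{1/2}$.
\end{enumerate}
\end{lem}
\begin{proof}
(i) The function $u$ is continuous, and changes by at most $D(p,p';U)$ when $p$ is replaced by $p'$.

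(ii) Let $p'$ be the starting point of a backward geodesic to $x$ in $\ol{B_{2\rho}(z)}$, and let $u'=D(p',\cdot\,;B_{3\rho}(z))$. Then $u'\ge u-u(p')$, with equality at $x$. So exit paths for $u$, stopped suitably, are exit paths for $u'$.

(iii) Let $\tau=\min_Ku$. The net meets $K$ if and only if, for each $\delta$, there are exit paths from $K$ along which $u>\tau-\delta$. Indeed, in that case the minimizer of $u$ on $K$ lies on the net. The function $u\wedge\tau$ is determined by the internal metric on $U\setminus K$.

(iv) Take a loop $\mathfrak l$ as in the definition of $\Lambda$, of length $\lambda$. Exit paths from $x$ cross it, so $u(x)\le\max_{\mathfrak l}u\le\min_{\mathfrak l}u+\lambda$. Paths from $p$ to $\ol{B_5}$ also cross it. This gives the first claim, and also $D(x,\mathfrak l)\le\lambda$, which gives the second.

(v) Let $\Omega_r$ be the unbounded component of $\{u>r\}$, so that $\bdy\B^\bullet_r(p)=\bdy\Omega_r$. The inclusion is clear. For a rational disk $B$ put $T(B)=\sup\{r:B\cap\Omega_r\ne\emptyset\}$. If $B$ contains a point $x$ of the net with $u(x)=r$, then $T(B)\ge r$. If $r$ is none of the numbers $T(B)$, then every such $B$ meets $\Omega_r$, so $x\in\bdy\Omega_r$.

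(vi) Subtract a large multiple of a bump function which equals $1$ near $[0,2]$ and is supported within distance $1/8$ of this segment. By~\eqref{eq-CM}, with positive probability $\{u\le u(0)\}$ lies within distance $1/4$ of $[0,2]$. The leftmost real point of this set is then on the net.
\end{proof}

By (ii) and~\eqref{eq-subadd}, a weak net measure satisfies
\begin{equation}\label{eq-mono}
\w^{z',\rho'}\le\w^{z,\rho}\ \text{ on }B_\rho(z)\qquad\text{whenever }B_{3\rho}(z)\subset B_{\rho'}(z').
\end{equation}

\section{Forcing a net to contain a given piece}\label{sec-surgery}

\subsection{Statement}

Fix $a>0$. Consider a pair $(p,U)$ with $\ol{B_7}\subset U$ and $p\notin\ol{B_7}$. Put $u=D(p,\cdot\,;U)$ and $\tau=\min_{\ol{B_5}}u$. We say that $(p,U)$ \emph{has slack} if $D(\bdy B_4,\bdy B_5)>a$ and, for every compact $K\subset U$, there is an exit path from $\bdy B_5$ along which $u\ge\tau+a$. Two facts are immediate.
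\begin{itemize}
\item Having slack is determined by $h$ outside $\ol{B_4}$. So is the function $u\wedge(\tau+a)$ when $D(\bdy B_4,\bdy B_5)>a$.
\item If $D(\bdy B_4,\bdy B_5)>a$ and $N(p,U)$ meets $B_1$, then $(p,U)$ has slack.
\end{itemize}

Let $\eta$ be the largest number $1/k$, with $k\ge100$ an integer, such that any two points of $\A_{4.5,\,5.5}$ within Euclidean distance $10\eta$ are at $D(\cdot,\cdot\,;\A_{4,6})$-distance at most $a/10$. Put
\[
a'=\tfrac12\min\big\{a/10,\ D(\bdy B_5,\bdy B_{5-\eta}),\ D(\bdy B_5,\bdy B_6)\big\},\qquad
\ell=\sup_{z,w\in\ol{B_2}}D(z,w;B_3).
\]
Thus $a'$ is determined by $h|_{\A_{4,7}}$ and $\ell$ by $h|_{B_3}$.

Fix a countable additive group $\{f_1,f_2,\dots\}\subset C_c^\infty(\A_{1,5})$ which contains, for each compact subset of each open set $O\subset\A_{1,5}$, a $[0,1]$-valued function equal to $1$ on the compact set and supported in $O$.

\begin{prop}\label{prop-surgery}
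There is an a.s.\ finite integer $J$, determined by $h|_{B_7}$, such that a.s.\ on $\{\ell\le a'/2\}$ the following holds. Let $(p,U)$ have slack, let $\wt p\in\bdy B_2$, and put $\wt u=D(\wt p,\cdot\,;B_3)$. Then $N(\wt p,B_3)\cap\ol{B_1}$ is covered by $J$ closed sets. For each such set $A$ there is $f\in\{f_1,\dots,f_J\}$ such that $u'=D_{h+f}(p,\cdot\,;U)$ and $N'=N_{h+f}(p,U)$ satisfy:
\begin{enumerate}[(a)]
\item $A\subset N'$;
\item on $A$, the function $u'-\wt u$ is constant and $\tau\le u'\le\tau+a'$;
\item if $y\in N'\setminus B_6$ and $u'(y)\le\tau+a'$, then $y\in N_h(p,U)$ and $u(y)=u'(y)$.
\end{enumerate}
\end{prop}

\subsection{A stability property of geodesics}

\begin{lem}\label{lem-stable}
Almost surely, for every geodesic $P:[0,T]\to\C$ and all $T_1\in(0,T)$ outside a countable set, there is $T_2\in(T_1,T)$ with the following property. For each neighborhood $O$ of $P(T_2)$ there is $\ep>0$ such that a path $\Pi$ passes through $P(T_2)$ whenever
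\begin{itemize}
\item it starts within distance $\ep$ of $P(T_1)$ and ends at distance $T$ from $P(0)$;
\item its length is at most $T-T_1+2\ep$; and
\item each of its subpaths contained in $O$ is a geodesic.
\end{itemize}
\end{lem}
\begin{proof}
For a geodesic $P'$ of length $T$ from $P(0)$, let $b(P')$ be the last time up to which it agrees with $P$. We claim that the values of $b$ do not accumulate in $(0,T)$. Otherwise there would be a uniformly convergent sequence $P_n'$ with distinct values $b(P'_n)\to b\in(0,T)$. Let $\delta=\min(b,T-b)/2$. For large $n$ the paths $P_n'$ agree with $P$ on $[0,\delta]$, and by Theorem~\ref{thm-conf} they agree with each other on $[\delta,T-\delta]$. So the values $b(P_n')$ are eventually equal, a contradiction.

If $T_1$ is not a value of $b$, choose $T_1<T_2<T_3<T$ such that $[T_1,T_3]$ contains no value of $b$. Suppose the assertion fails for paths $\Pi_n$, with $\ep_n\to0$. Parametrize them by length and pass to a uniform limit $\Pi$. The concatenation of $P|_{[0,T_1]}$ and $\Pi$ has length at most $T$ and ends at distance $T$, so it is a geodesic. Hence it agrees with $P$ up to time $T_3$. For small $\delta$ and large $n$, the restrictions of $\Pi_n$ to $[T_2-T_1-\delta,T_2-T_1+\delta]$ lie in $O$. They are thus geodesics which converge to $P|_{[T_2-\delta,T_2+\delta]}$. By Theorem~\ref{thm-conf} they eventually contain $P(T_2)$, a contradiction.
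\end{proof}

\subsection{Proof of Proposition~\ref{prop-surgery}}

Let $\mathcal P$ be the set of $D(\cdot,\cdot\,;B_3)$-geodesics in $\ol{B_2}$ from $\bdy B_2$ to $\ol{B_1}$. It is compact in the uniform topology. In Steps 1 and 2 we attach to each $(q,P)\in\bdy B_5\times\mathcal P$ a function $f$ and a closed neighborhood $I\times\mathcal U$, using only $h|_{B_7}$. Finitely many of these neighborhoods cover $\bdy B_5\times\mathcal P$. We let $J$ bound their number and the indices of their functions.

\medskip\noindent\textit{Step 1: the entrance point.}
Parametrize $P$ by length, with time $0$ at its last visit to $\bdy B_{3/2}$, and put $o=P(0)$. Choose $T$ so small that the closed $D$-ball of radius $4T$ about $o$ lies in $\A_{5/4,7/4}$. On the ball of radius $2T$, the metrics $D$ and $D(\cdot,\cdot\,;B_3)$ then agree.

For every $\varrho$ slightly less than $3/2$, the last visit of $P$ to $\bdy B_\varrho$ occurs during $(0,T)$. These times are uncountably many, so we can choose $\varrho$ such that this time $T_1$ is allowed in Lemma~\ref{lem-stable}. Let $T_2$ be given by that lemma, and put $p_i=P(T_i)$. By Theorem~\ref{thm-conf}, $P$ has a closed neighborhood $\mathcal U$ in $\mathcal P$ all of whose paths traverse $P|_{[0,T]}$ and stay in $\ol{B_\varrho}$ after $p_1$.

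Choose a neighborhood $O$ of $p_2$ such that geodesics between points of $O$ stay in $B_\varrho$. Let $\ep$ be given by Lemma~\ref{lem-stable}, decreased so that $\ep\le a'/4$ and $T_1+\ep<T$.

\medskip\noindent\textit{Step 2: the tube and the wall.}
Choose a smooth angle function $\theta(r)$ which equals $\arg p_1$ for $r\le2$ and $\arg q$ for $r\ge4$. Let $\Gamma=\{re^{i\theta(r)}:\varrho\le r\le5\}$. For $\kappa\in(0,\eta)$, define
\begin{align*}
\mathsf T&=\{re^{i\phi}:\varrho\le r\le5,\ |\phi-\theta(r)|\le\kappa\},\\
\mathsf W&=\{re^{i\phi}:\varrho+\kappa\le r\le5-2\eta,\ \kappa\le|\phi-\theta(r)|\le\pi\}.
\end{align*}
The wall $\mathsf W$ is path connected, and $\mathsf W\cup\mathsf T$ contains the annulus $\{\varrho+\kappa\le|w|\le5-2\eta\}$. Take $\kappa$ so small that each point of $\mathsf T\cap\ol{B_{\varrho+\kappa}}$ is within $D$-distance $\ep$ of $p_1$.

Let $\chi_+$ be a bump function equal to $1$ near $\mathsf W$ and supported in $\A_{\varrho,5-\eta}\setminus\Gamma$. Choose points of $\Gamma$ near its two ends which are joined to these ends by paths of length at most $\ep/3$ avoiding $\operatorname{supp}\chi_+$. Let $\chi_-$ be a bump function equal to $1$ near the arc of $\Gamma$ between these two points, and supported in $\operatorname{int}\mathsf T\setminus\operatorname{supp}\chi_+$. Both are taken from our countable group. Put $f=K(\chi_+-\chi_-)$ and $D'=D_{h+f}$. For a large integer $K$:
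\begin{itemize}
\item $D'(q,p_1;B_6)\le\ep$, and every path from $\bdy B_5$ to $\mathsf W$ has $D'$-length greater than $a$;
\item $f=0$ on $\ol{B_\varrho}$, $\ f\ge0$ off $\mathsf T$, and $f\le0$ off $B_{5-\eta}$.
\end{itemize}
Let $I$ be a closed arc of $\bdy B_5$ around $q$ whose points are within distance $\ep$ of $q$ for both $D(\cdot,\cdot\,;B_6)$ and $D'(\cdot,\cdot\,;B_6)$.

\medskip\noindent\textit{Step 3: property (c).}
Let $(p,U)$ have slack. A path from $p$ of $D$-length less than $\tau+2a'$ does not enter $B_{5-\eta}$. Hence
\begin{equation}\label{eq-faster}
u'\le u\quad\text{on }\{u\le\tau+a'\}.
\end{equation}
A path from $p$ to $y\notin B_6$ of $D'$-length less than $\tau+2a'$ avoids $\ol{B_5}$. So if $u'(y)\le\tau+a'$, then $u(y)\le u'(y)$, and equality holds by~\eqref{eq-faster}. By~\eqref{eq-faster} again, a path along which $u'>u'(y)-\delta$ also has $u>u(y)-\delta$. This proves (c).

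Fix $q^*\in\bdy B_5$ with $u(q^*)=\tau$. To each neighborhood $I\times\mathcal U$ of our cover with $q^*\in I$, associate the closed set $A$ of points $x\in N(\wt p,B_3)\cap\ol{B_1}$ which have a backward geodesic for $\wt u$ in $\mathcal U$. These sets cover $N(\wt p,B_3)\cap\ol{B_1}$. Fix one of them and a point $x\in A$. By construction,
\begin{equation}\label{eq-upper}
u'(p_2)\le\tau+2\ep+T_2-T_1,\qquad u'(x)-u'(p_2)\le\wt u(x)-\wt u(p_2).
\end{equation}
In particular $u'(x)\le\tau+2\ep+\ell\le\tau+a'$. Moreover $u'\ge\tau$ on $\ol{B_5}$ and $u'>\tau+a$ on $\mathsf W$.

\medskip\noindent\textit{Step 4: from the wall to infinity.}
Points of $\mathsf T\setminus B_{5-2\eta}$ are within Euclidean distance $10\eta$ of $q$, so $u\le\tau+a/5$ there. We claim that
\begin{equation}\label{eq-outer}
|y|\ge5-2\eta\ \text{ and }\ u(y)\ge\tau+0.9a\quad\Longrightarrow\quad u'(y)>\tau+a'.
\end{equation}
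Suppose a path from $p$ to $y$ has $D'$-length less than $\tau+2a'$. It avoids $\mathsf W$. It must meet $\mathsf T$, since otherwise its $D'$-length is at least $u(y)$. Its last point $z$ in $\mathsf T$ has $|z|\ge5-2\eta$, because after $z$ it avoids $\mathsf W\cup\mathsf T$. The part after $z$ has $D'$-length at least $u(y)-u(z)\ge0.7a$, and the part before $z$ has $D'$-length at least $\tau$. This is a contradiction.

Take an exit path as in the definition of slack, from its last visit to $\bdy B_5$ onwards. Extend it radially inwards to $\bdy B_{5-2\eta}$. Along the extended path $u\ge\tau+0.9a$. So its inner endpoint is not in $\mathsf T$, and hence is in $\mathsf W$. By~\eqref{eq-outer}, there are thus exit paths from $\mathsf W$ along which $u'>u'(x)$.

\medskip\noindent\textit{Step 5: from $x$ to the wall.}
We claim that
\begin{equation}\label{eq-inner}
|y|\le\varrho+\kappa,\quad\wt u(y)\ge\wt u(o)+T,\quad u'(y)\le\tau+a
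\quad\Longrightarrow\quad u'(y)-u'(p_2)\ge\wt u(y)-\wt u(p_2).
\end{equation}
Suppose this fails for some $y$. We have $D(o,y)\ge T$, so $y\notin\mathsf T$. A backward geodesic for $u'$ from $\bdy B_6$ to $y$ avoids $\mathsf W$, so it meets $\mathsf T$. Let $z$ be its last point in $\mathsf T$. After $z$ it stays in $B_{\varrho+\kappa}$, and $f\ge0$ along it. In particular $D(z,p_1)\le\ep$.

Let $\Pi$ be its part from $z$ to the first subsequent point $y'$ with $D(o,y')=T$. The remaining part gives
\[
u'(y)-u'(y')\ge\wt u(y)-\wt u(y')\ge\wt u(y)-\wt u(o)-T.
\]
Since $\wt u(p_2)=\wt u(o)+T_2$ and~\eqref{eq-inner} fails, we obtain
\begin{equation}\label{eq-contra}
u'(y')<u'(p_2)+T-T_2 .
\end{equation}
By~\eqref{eq-upper}, the $D$-length of $\Pi$ is at most $u'(y')-\tau<T-T_1+2\ep$. Its subpaths in $O$ are $D$-geodesics, since $f=0$ on $B_\varrho$. By Lemma~\ref{lem-stable}, $\Pi$ passes through $p_2$. Then $u'(y')\ge u'(p_2)+D(p_2,y')\ge u'(p_2)+T-T_2$, which contradicts~\eqref{eq-contra}.

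Taking $y=x$ in~\eqref{eq-inner} and using~\eqref{eq-upper} gives $u'(x)-\wt u(x)=u'(p_2)-\wt u(p_2)$. This proves (b).

Finally, let $0<\delta<\wt u(x)-\wt u(o)-T$. Take an exit path from $x$ along which $\wt u>\wt u(x)-\delta$, and stop it on $\bdy B_{\varrho+\kappa}$. It avoids $\mathsf T$, so it ends in $\mathsf W$. By~\eqref{eq-inner} and (b), we have $u'>u'(x)-\delta$ along it. Continue it through $\mathsf W$ and then along a path from Step 4. This proves (a). \qed

\medskip
When we undo the shift by $f$ using~\eqref{eq-CM}, we will use the positive random variable
\[
\varpi=\min_{i\le J}2^{-i}e^{-(h,f_i)_\nabla-\frac12(f_i,f_i)_\nabla}.
\]
Write $f_i^{z,\rho}=f_i((\cdot-z)/\rho)$. Summing~\eqref{eq-CM} over $i$ shows that, for $F\ge0$ and $B_{8\rho}(z)\subset B_8$,
\begin{equation}\label{eq-undo}
\E\Big[\varpi(h^{z,\rho})\sum_{i\le J(h^{z,\rho})}F(h+f_i^{z,\rho})\Big]\le\E[F(h)].
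\end{equation}

\section{Uniqueness}\label{sec-unique}

\begin{prop}[Comparison]\label{prop-compare}
Let $\w$ and $\wt\w$ be weak net measures with exponents $(s,t)$ and $(\wt s,\wt t)$, where $s\ge\wt s$ and $t\ge\wt t$. There is a constant $C$ such that for each $(z',\rho')$, a.s.\ $\w^{z',\rho'}|_\N\le C\,\wt\w$. If $(s,t)\ne(\wt s,\wt t)$, then a.s.\ $\w^{z',\rho'}|_\N=0$.
\end{prop}
\begin{proof}
\textit{Step 1: a good event.}
Choose $a$ such that $D(\bdy B_4,\bdy B_5)>a$ with probability greater than $\mathbf p$. Put
\[
X=\one_{\{\ell\le a'/2\}}\,\wt\w(B_1)\,\varpi,\qquad
Y=\E\big[X\,\big|\,h|_{\C\setminus\ol{B_4}}\big],\qquad
Y^+=\E\big[\w(B_1)\,\big|\,h|_{\C\setminus\ol{B_4}}\big].
\]
Almost surely $Y^+<\infty$. For each $\ep>0$, the event $\{\ell\le\ep,\ \wt\w(B_1)>0\}$ has positive probability, as one sees by subtracting a bump function equal to a large constant on $B_3$. This event depends only on $h|_{B_3}$, and $a'$ is determined by the conditioning. So $Y>0$ a.s.

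Both $Y$ and $Y^+$ are determined by $h|_{\A_{4,7}}$. For large $A$, Lemma~\ref{lem-good} therefore applies to
\[
G=\{D(\bdy B_4,\bdy B_5)>a,\ Y\ge1/A,\ Y^+\le A\}.
\]

\medskip\noindent\textit{Step 2: one disk.}
Suppose $B_{8\rho}(z)\subset B_1$, and write $\s=\s(z,\rho)$. Let $G_z$ be the event $G$ for $h^{z,\rho}$. Let $S_z$ be the event that, for some $p\in\bdy B_2$, the pair $(p,B_3)$ has slack after the change of coordinates $w\mapsto(w-z)/\rho$. Let $H_z=\{\rho^{t-\wt t}\s^{s-\wt s}\le\ep\}$. Here $\ep=1$ if the exponents are equal, and $\ep>0$ is arbitrary otherwise. All three events are determined by $h$ outside $\ol{B_{4\rho}(z)}$.

Let $\Phi\ge0$ be determined by $h$ outside $B_{5\rho}(z)$. If $G_z$ occurs and $\N$ meets $B_\rho(z)$, then $S_z$ occurs. Conditioning on $h$ outside $\ol{B_{4\rho}(z)}$ twice gives
\begin{align*}
\E\big[\Phi\one_{G_z\cap H_z}\one_{\{\N\cap B_\rho(z)\neq\emptyset\}}\w^{z,\rho}(\C)\big]
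&\le A\ep\,\E\big[\Phi\one_{G_z\cap S_z}\rho^{\wt t}\s^{\wt s}\big]\\
&\le A^2\ep\,\E\big[\Phi\one_{S_z}\rho^{\wt t}\s^{\wt s}X(h^{z,\rho})\big].
\end{align*}
On $S_z\cap\{X(h^{z,\rho})>0\}$, Proposition~\ref{prop-surgery}(a) gives $\N^{z,\rho}\subset\bigcup_{i\le J}\N_{h+f_i^{z,\rho}}$. By~\eqref{eq-subadd}, it follows that $\wt\w^{z,\rho}(\C)\le\sum_{i\le J}\wt\w_{h+f_i^{z,\rho}}(B_\rho(z))$. The shifts do not change $\Phi$. So~\eqref{eq-undo} yields
\begin{equation}\label{eq-one-disk}
\E\big[\Phi\one_{G_z\cap H_z}\one_{\{\N\cap B_\rho(z)\neq\emptyset\}}\w^{z,\rho}(\C)\big]\le A^2\ep\,\E\big[\Phi\,\wt\w(B_\rho(z))\big].
\end{equation}

\medskip\noindent\textit{Step 3: summing over disks.}
Let $g\ge0$ be continuous with compact support in $B_1\cap B_{\rho'}(z')$. Let $\Phi\geq0$ be a bounded continuous function of finitely many pairings of $h$ with test functions. Define $\Phi_{z,k}$ in the same way, after multiplying the test functions by a rescaled smooth cutoff which vanishes on $B_{6\rho_k}(z)$ and equals $1$ off $B_{7\rho_k}(z)$. This changes each pairing by a centered Gaussian of variance $O(\rho_k^4\log\rho_k^{-1})$. So a.s.\ $\Phi_{z,k}\to\Phi$ uniformly over $z\in\Z_k\cap B_1$.

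By~\eqref{eq-thick}, a.s.\ $H_z$ holds for all $z\in\Z_k\cap B_1$ once $k$ is large. By Lemma~\ref{lem-good} and~\eqref{eq-mono}, a.s.
\[
\Phi\int_\N g\,d\w^{z',\rho'}\le\liminf_{n\to\infty}\frac2n\sum_{k=n+1}^{2n}\sum_{z\in\Z_k}\Phi_{z,k}\,g(z)\one_{G_z\cap H_z}\one_{\{\N\cap B_{\rho_k}(z)\ne\emptyset\}}\w^{z,\rho_k}(\C).
\]
Apply Fatou's lemma and~\eqref{eq-one-disk}. The disks at each level have bounded overlap and $\E[\wt\w(B_1)]<\infty$, so dominated convergence gives
\[
\E\Big[\Phi\int_\N g\,d\w^{z',\rho'}\Big]\le CA^2\ep\,\E\Big[\Phi\int g\,d\wt\w\Big].
\]
As $\Phi$ and $g$ are arbitrary, the proposition follows.
\end{proof}

\begin{prop}\label{prop-unique}
Two net measures with the same exponents differ by a deterministic factor. There cannot be net measures with distinct exponents $(s,t)$ and $(\wt s,\wt t)$ such that $s\ge\wt s$ and $t\ge\wt t$.
\end{prop}
\begin{proof}
The second claim is Proposition~\ref{prop-compare} with $(z',\rho')=(0,1)$. Suppose $\m$ and $\wt\m$ have the same exponents. Then $\m\le C\wt\m$ on $\N$, hence on every $\N^{z,\rho}$ by Axioms III and IV, hence everywhere. Let $C_*$ be the least such constant.

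The difference $C_*\wt\m-\m$ is defined consistently on the sets $\N^{z,\rho}$. If it is not a.s.\ zero, then it is a net measure with the same exponents. By what we have just shown, it is then at least $c\,\wt\m$ for some $c>0$. This contradicts the minimality of $C_*$.
\end{proof}

\section{Existence}\label{sec-exist}

\subsection{The function $\Psi$}

The next lemma lets us insert local functionals into~\eqref{eq-pressure}. The point is that they need only a moment of order slightly more than one.

\begin{lem}\label{lem-first}
Let $s\ge0$, $q>1$ and $\beta>0$. There is $C$ such that the following holds for $\rho\le1/10$. Let $\Z\subset\ol{B_1}$ have at most $K$ points in each disk of radius $\rho$. For $z\in\Z$, let $F_z\ge0$ be a function of $h^{z,\rho}|_{B_8}$. Then
\[
\sum_{z\in\Z}\E\big[\one_{E(z,\rho)}\s(z,\rho)^sF_z\big]\le CK\rho^{-\Psi(s)-\beta}\max_z\|F_z\|_q .
\]
\end{lem}
\begin{proof}
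We may assume $\max_z\|F_z\|_q=1$ and that $\rho$ is small. Fix a large $m$, take $R$ from Lemma~\ref{lem-hyper} for the exponents $q$ and $4m$, and put $r=R\rho$. We have $E(z,\rho)\subset E(z,r)$, and the latter event is determined by $h$ outside $B_{8r}(z)$. So each term is at most $C\,\E[\one_{E(z,r)}\s(z,r)^s\Xi_z]$, with $\|\Xi_z\|_{4m}\le1$.

For $z'\in B_r(z)\cap B_1$, we have $E(z,r)\subset E(z',2r)$, and $\s(z,r)/\s(z',2r)$ has bounded moments of every order. Averaging over $z'$ bounds our sum by
\[
CK\rho^{-2}\int_{B_1}\E\big[\one_{E(z',2r)}\s(z',2r)^s\,\Xi'_{z'}\big]\,dz',\qquad\|\Xi'_{z'}\|_{2m}\le1 .
\]
By H\"older's inequality this is at most
\[
CK\,a(2r,s)^{1-1/m}\Big(\rho^{-2}\int_{B_1}\E\big[\s(z',2r)^s(\Xi'_{z'})^m\big]dz'\Big)^{1/m}.
\]
By the Cauchy--Schwarz inequality the last factor is at most $C\rho^{-C_s/m}$, where $C_s$ depends only on $s$ and $\gamma$. Now take $m$ large.
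\end{proof}

\begin{lem}\label{lem-pressure}
The function $\Psi$ is finite and convex on $\mathbb R$, and
\begin{equation}\label{eq-decrease}
\Psi(s')\le\max\{\Psi(s)-c_0(s'-s),\,-c_0\},\qquad0\le s<s'\le Q/\xi .
\end{equation}
It has a unique zero $\Delta\in[0,Q/\xi]$, and $2<\Delta\le d_\gamma$. Almost surely, $\N^*$ has $D$-Hausdorff dimension at most $\Delta$.
\end{lem}
\begin{proof}
Convexity is H\"older's inequality, and lognormal moments give $\Psi<\infty$. By Lemma~\ref{lem-net}(vi), $\Psi(0)\ge0$, so convexity gives $\Psi>-\infty$. Splitting according to whether $\s\le\rho^{c_0}$ and using~\eqref{eq-thick} gives~\eqref{eq-decrease}. Since $\gamma Q-\gamma^2/2=2$, we have $\E[\s(z,\rho)^{d_\gamma}]\asymp\rho^2$, so $\Psi(d_\gamma)\le0$. As $d_\gamma<Q/\xi$, the zero exists, is unique, and is at most $d_\gamma$.

By Lemma~\ref{lem-net}(iv), the set $\N\cap B_{\rho_k}(z)$ has $D$-diameter at most $3\s(z,\rho_k)\Lambda(h^{z,\rho_k})$. For $s\in(\Delta,Q/\xi]$, Lemma~\ref{lem-first} shows that the expected sum over $z\in\Z_k\cap B_1$ of the $s$-th powers of these diameters tends to $0$. So $\N\cap B_{1/2}$ has dimension at most $\Delta$. Countably many rescaled copies of this set cover $\N^*$. Finally, the metric net has dimension greater than $2$ by~\cite{BGH}, so $\Delta>2$.
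\end{proof}

For the rest of the paper, fix $s\in[1,\Delta]$ and $t=\Psi(s)\ge0$. By~\eqref{eq-decrease}, we can fix $q=1+\theta\in(1,2)$ and $\delta>0$ such that
\begin{equation}\label{eq-gap}
sq\le Q/\xi,\qquad\Psi(sq)<(t-\delta)q .
\end{equation}

\subsection{A reverse H\"older inequality}

Call $\omega:(0,1]\to[0,\infty)$ \emph{admissible} if $\omega(\rho)\le\rho^{-\delta}$ and $\omega(\lambda\rho)\le\lambda^{-\delta}\omega(\rho)$ for all $\lambda,\rho\in(0,1]$. Define a measure on $\ol{B_1}\times(0,1/10]$ by
\begin{equation}\label{eq-approx}
M_\omega(dz\,d\rho)=\omega(\rho)\,\rho^{t-2}\,\s(z,\rho)^s\,\one_{E(z,\rho)}\,dz\,\frac{d\rho}\rho .
\end{equation}
It is determined by $h|_{B_3}$. Let $W=W(h)$ be its total mass.

\begin{prop}\label{prop-RH}
There is $C$ such that $\|W\|_q\le C(1+\E[W])$ for every admissible $\omega$.
\end{prop}
\begin{proof}
Multiplying $\omega$ by $\one_{\{\rho\ge\ep\}}$ preserves admissibility. By monotone convergence, we may therefore assume $\|W\|_q<\infty$. Fix $1<q_2<q_3<q_1<q$. By interpolation it suffices to prove
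\begin{equation}\label{eq-RH}
\E[W^q]\le C(1+\|W\|_{q_1})^q .
\end{equation}
In this proof, $\Xi$ denotes variables with finite moments of all orders, bounded independently of $\omega$ and of the level $j$.

\medskip\noindent\textit{Step 1: boxes.}
Let $\mathcal S_j$ be the set of half-open squares of the grid $\Z_j$ which meet $\ol{B_1}$. For $S\in\mathcal S_j$, choose $z_S\in S\cap\ol{B_1}$ and put
\[
m(S)=M_\omega\big(S\times(0,\rho_j/10]\big),\qquad
m_{\rm top}(S)=M_\omega\big(S\times(\rho_{j+1}/10,\rho_j/10]\big).
\]
Let $W_S=W(h^{z_S,\rho_j})$. For $j\ge2$, Lemma~\ref{lem-net}(ii), admissibility and a change of variables give
\begin{equation}\label{eq-box}
\begin{split}
m(S)&\le\one_{E(z_S,\rho_j)}\,\rho_j^{t-\delta}\,\s(z_S,\rho_j)^s\,W_S,\\
m_{\rm top}(S)&\le\one_{E(z_S,\rho_j)}\,\rho_j^{t-\delta}\,\s(z_S,\rho_j)^s\,\Xi .
\end{split}
\end{equation}
By Lemma~\ref{lem-hyper}, there is $R\ge100$ such that
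\begin{equation}\label{eq-sep}
\|W_SW_{S'}^\theta\|_{q_3}\le\|W\|_{q_1}^q\qquad\text{if }S,S'\in\mathcal S_j\text{ and }\operatorname{dist}(S,S')>R\rho_j .
\end{equation}
Fix $j_0$ with $2R\rho_{j_0}\le1/10$. Let $m^*(S)$ be the sum of $m(S')$ over the $S'\in\mathcal S_j$ with $\operatorname{dist}(S,S')\le R\rho_j$. For $j>j_0$, put $g(S)=m^*(\widehat S)-m^*(S)$, where $\widehat S\in\mathcal S_{j-1}$ contains $S$. This is a sum of boundedly many terms of two kinds: $m_{\rm top}(S')$ with $S'\in\mathcal S_{j-1}$, and $m(S')$ with $S'\in\mathcal S_j$ separated from $S$ as in~\eqref{eq-sep}. For $j=j_0$, put $g(S)=W-m^*(S)$. This has the same form, with the mass $W_0$ of $\{\rho>\rho_{j_0}/10\}$ in place of the terms of the first kind.

\medskip\noindent\textit{Step 2: expanding $W^q$.}
Consider a point $(z,\rho)$ counted in $m_{\rm top}(S_k)$, where $k\ge j_0$, and let $S_j\in\mathcal S_j$ contain $z$. Then $W=\sum_{j=j_0}^kg(S_j)+m^*(S_k)$. Use the subadditivity of $x\mapsto x^\theta$ and integrate against $M_\omega$ to get
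\begin{equation}\label{eq-expand}
W^q\le W_0W^\theta+\sum_{j\ge j_0}\sum_{S\in\mathcal S_j}\big(m(S)g(S)^\theta+m_{\rm top}(S)m^*(S)^\theta\big).
\end{equation}
Let $j>j_0$ and $r=2R\rho_j$. By~\eqref{eq-box}, the summand for $S$ is at most
\[
\one_{E(z_S,r)}\,\rho_j^{(t-\delta)q}\,\s(z_S,r)^{sq}F_S .
\]
Here $F_S$ is a function of $h^{z_S,r}|_{B_8}$. It is a sum of boundedly many terms $\Xi W_S$, $\ \Xi W_{S'}^\theta$, and $\Xi W_SW_{S'}^\theta$, where in the last case $S'$ is separated from $S$. By~\eqref{eq-sep} and H\"older's inequality,
\[
\|F_S\|_{q_2}\le C(1+\|W\|_{q_1})^q.
\]
By Lemma~\ref{lem-first}, level $j$ contributes at most $C\rho_j^{(t-\delta)q-\Psi(sq)-\beta}(1+\|W\|_{q_1})^q$ to the expectation of~\eqref{eq-expand}. For small $\beta$ this is summable, by~\eqref{eq-gap}. The finitely many terms with $j=j_0$, and the term $W_0W^\theta$, are bounded directly by~\eqref{eq-sep} and H\"older's inequality. This proves~\eqref{eq-RH}.
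\end{proof}

\subsection{Proof of Theorem~\ref{thm-main}}

\begin{lem}\label{lem-weak}
There is a weak net measure $\w$ with exponents $(s,t)$ and $\|\w(B_1)\|_q<\infty$.
\end{lem}
\begin{proof}
For $\rho\le\rho'\le2\rho$ we have $E(z,\rho)\subset E(z,\rho')$, and this larger event and $\s(z,\rho')$ are jointly independent of $h_{8\rho}(z)-h_{8\rho'}(z)$. So $a(\rho,s)\le Ca(\rho',s)$. It follows that $\int_0^{1/10}\rho^{t+\beta}a(\rho,s)\,d\rho/\rho$ is finite for $\beta>0$ and infinite for $\beta<0$. Put
\[
\omega_n(\rho)=\min\{\rho^{-\delta/n},\,A_n\rho^{\delta/n}\},
\]
which is admissible. Let $Z_n$ be the expected mass of $M_{\omega_n}$. It is finite, and we can choose $A_n$ so large that $Z_n\ge n$. By Proposition~\ref{prop-RH}, the total masses of $M_{\omega_n}/Z_n$ are bounded in $L^q$.

Let $(g_i)$ be dense in the unit ball of $C(\ol{B_1})$. Apply weak compactness and Mazur's lemma in $L^q(\mathbb P;\ell^2)$ to the vectors $(2^{-i}Z_n^{-1}\int g_i(z)\,dM_{\omega_n})_i$, and then pass to a subsequence. We obtain convex combinations $\ol\omega_n$ of $\{\omega_k/Z_k:k\ge n\}$ such that the $z$-marginals of $M_{\ol\omega_n}$ a.s.\ converge weakly to a measure $M_\infty$ on $\ol{B_1}$. Its mass is in $L^q$ and has mean $1$. The weights satisfy
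\begin{equation}\label{eq-slow}
\ol\omega_n(\rho)\le\rho^{-\delta}/n,\qquad
\lambda^{\delta/n}\le\ol\omega_n(\lambda\rho)/\ol\omega_n(\rho)\le\lambda^{-\delta/n}\quad\text{for }\lambda\le1 .
\end{equation}

Let $\w=M_\infty|_{B_1}$. It is a function of $h|_{B_3}$ and has Weyl exponent $s$. By the first bound in~\eqref{eq-slow}, values of $\rho$ bounded away from $0$ do not contribute to the limit. So $\w$ is carried by $\N$, by Lemma~\ref{lem-net}(i).

The convergence holds a.s.\ for each of the fields $(h+f)^{z,r}$, by~\eqref{eq-CM} and Weyl scaling. Change variables and use the second bound in~\eqref{eq-slow}. We find that, on compact subsets of $B_r(z)$, the measure $\w^{z,r}$ is the limit of
\[
\int_0^{\rho_*}\ol\omega_n(\rho)\,\rho^{t-2}\,\s(x,\rho)^s\,\one_{\{\N^{z,r}\cap\ol{B_{8\rho}(x)}\ne\emptyset\}}\,\frac{d\rho}{\rho}\,dx
\]
for any sufficiently small $\rho_*$. The indicator is monotone and subadditive in the set, which gives~\eqref{eq-subadd}. The same argument with Lemma~\ref{lem-net}(ii) shows that $M_\infty\le\sum_z\w^{z,1/10}$, where the sum is over finitely many $z\in\ol{B_1}$ whose disks $B_{1/10}(z)$ cover $\ol{B_1}$. So $\w\neq0$ with positive probability.
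\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-main}]
Let $\m$ be the least measure which dominates $\w^{z,\rho}$ for all rational $(z,\rho)$. It is carried by $\N^*$ and satisfies Axiom~III.

By~\eqref{eq-mono}, on any open set $V$ we may restrict the supremum to disks with $B_{3\rho}(z)\subset V$. This gives Axiom~II. For the same reason, the supremum is a.s.\ unchanged if the rational pairs are replaced by another countable dense set of pairs. This gives Axiom~IV.

Proposition~\ref{prop-compare} with $\wt\w=\w$ gives
\begin{equation}\label{eq-Lq}
\w\le\m|_\N\le C\w .
\end{equation}
So Axiom~I holds, and $\m(\N)\in L^q$. Thus $\m$ is a net measure with exponents $(s,\Psi(s))$. The remaining assertions follow from Proposition~\ref{prop-unique} and Lemma~\ref{lem-pressure}.
\end{proof}

\section{Slicing the net measure}\label{sec-slice}

Let $\m$ be the net measure with exponents $(s,t)$. Fix $(p,U)$ and put $u=D(p,\cdot\,;U)$. Let $m$ be the restriction of $\m$ to $N(p,U)\setminus\{p\}$. By Lemma~\ref{lem-net}(ii), it is locally finite on $U\setminus\{p\}$.

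\subsection{Absolute continuity}

\begin{prop}\label{prop-ac}
Almost surely $m=\int L_r\,dr$, where $L_r$ is carried by $N(p,U)\cap\{u=r\}$. For a.e.\ $r$ and every small $\beta>0$, the measure $L_r$ is a countable sum of measures of finite energy for the kernel
\[
K(x,x')=D(x,x')^{-\sigma}|x-x'|^{-\sigma'},\qquad\sigma=(1-\beta)(s-1),\quad\sigma'=(1-\beta)t .
\]
In particular, $L_r$ has no atoms.
\end{prop}
\begin{proof}
By Axioms III and IV and a covering argument, we may assume that $\ol{B_8}\subset U$ and $p\notin\ol{B_8}$, and restrict $m$ to $B_{1/2}$. Then $m$ is carried by $\N$. Whenever $B_{8\rho}(z)\subset B_1$,
\begin{equation}\label{eq-m-box}
m(B_\rho(z))\le\one_{E(z,\rho)}\,\m(\N^{z,\rho}),\qquad\m(\N^{z,\rho})=\rho^t\s(z,\rho)^s\,\m_{h^{z,\rho}}(\N_{h^{z,\rho}}).
\end{equation}
The last factor is in $L^q$, by~\eqref{eq-Lq}. For $q'\in(1,q)$, Lemma~\ref{lem-first} and~\eqref{eq-decrease} give $\E\sum_{z\in\Z_k}m(B_{\rho_k}(z))^{q'}\to0$. So $m$ has no atoms.

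Put $s_1=2s-1-\sigma=s+\beta(s-1)$. Since $s>1$ or $t>0$, we have $\sigma+\sigma'>0$. For small $\beta$, \eqref{eq-decrease} also gives
\begin{equation}\label{eq-gap2}
2t-\sigma'-\Psi(s_1)>0 .
\end{equation}
Fix a small $\ep>0$. For large $j$, write $r=\rho_j$, $\ k=j+\lceil\ep j\rceil$, $\ \rho=\rho_k$ and $\vartheta=\rho/r\asymp r^\ep$.

\medskip\noindent\textit{Step 1: removing thick points.}
Call $z\in\Z_k$ \emph{$j$-thin} if
\[
\s(z,\rho)\Lambda(h^{z,\rho})<D\big(\bdy B_{r/100}(z),\bdy B_{r/50}(z)\big).
\]
The left side is the infimum of the lengths of loops around $\A_{6\rho,7\rho}(z)$. For $z_0\in\Z_j$, apply~\eqref{eq-thick} and the moment bounds for distances to the field $h^{z_0,r}$. A union bound shows that all $z\in\Z_k\cap B_{2r}(z_0)$ are $j$-thin, except on an event of probability $O(\vartheta^{c_0})$. This event is determined by $h^{z_0,r}|_{B_8}$.

Now use~\eqref{eq-m-box} at scale $r$, H\"older's inequality and Lemma~\ref{lem-first}. The expected $m$-mass of the union of the disks $B_\rho(z)$ over points $z$ which are not $j$-thin is $O(r^c)$ for some $c>0$. Let $\mathcal X_{j_1}$ be the set of points which avoid these unions for all $j\ge j_1$. Almost surely, $m$ is carried by $\bigcup_{j_1}\mathcal X_{j_1}$.

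\medskip\noindent\textit{Step 2: transversality.}
Let $z_0\in\Z_j$, and let $z,z'\in\Z_k\cap B_{2r}(z_0)$ satisfy $|z-z'|\ge r/20$. Let $\tau_z$ be the minimum of $u$ on $\ol{B_{6\rho}(z)}$. Let $H$ be the event that $z$ and $z'$ are $j$-thin, $\tau_{z'}\le\tau_z$, and $E(z_0,r)$ occurs.

Let $\phi$ be a rescaled copy of a fixed $[0,1]$-valued bump function, supported in $\A_{3\rho,6\rho}(z)$ and equal to $1$ on $\A_{4\rho,5\rho}(z)$. Write $h=h^\perp+\lambda\phi$, where $\lambda$ is a Gaussian variable with a fixed non-degenerate law and is independent of $h^\perp$. The event $H$ and the restrictions of $\m$ to $\N^{z,\rho}$ and $\N^{z',\rho}$ are determined by $h^\perp$. Condition on $h^\perp$, assume $H$, and let $x\in B_\rho(z)$ and $x'\in B_\rho(z')$.

The value $u(x')$ does not depend on $\lambda$. Indeed, take a short loop around $\A_{6\rho,7\rho}(z')$. A path from $p$ to $x'$ which visits $\operatorname{supp}\phi$ has length at least $\tau_z+D(\bdy B_{r/100}(z'),\bdy B_{r/50}(z'))$ when it last meets this loop. But $z'$ is $j$-thin and $\tau_{z'}\le\tau_z$, so every point of the loop is reached by a shorter path which avoids $\operatorname{supp}\phi$.

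On the other hand, every path from $p$ to $x$ crosses $\A_{4\rho,5\rho}(z)$. So raising $\lambda$ to $\lambda'$ raises $u(x)$ by at least $(e^{\xi\lambda'}-e^{\xi\lambda})D^\perp$, where
\[
D^\perp=D_{h^\perp}(\bdy B_{4\rho}(z),\bdy B_{5\rho}(z))\ge e^{-\xi|\lambda|}D(\bdy B_{4\rho}(z),\bdy B_{5\rho}(z)).
\]
As $e^{\xi\lambda}$ has a bounded density, the conditional probability that $|u(x)-u(x')|\le\zeta$ is at most $C\zeta/D^\perp$. Moreover,
\[
K(x,x')\le Cr^{-\sigma'}D(\bdy B_{6\rho}(z),\bdy B_{7\rho}(z))^{-\sigma},
\]
and this bound is determined by $h^\perp$. Bound $m$ on the two small disks by the restrictions of $\m$ to $\N^{z,\rho}$ and $\N^{z',\rho}$. We obtain
\begin{multline*}
\E\Big[\frac{\one_H}\zeta\int_{B_\rho(z)}\int_{B_\rho(z')}\one_{\{|u(x)-u(x')|\le\zeta\}}K(x,x')\,m(dx')\,m(dx)\Big]\\
\le r^{2t-\sigma'}\,\E\big[\one_{E(z_0,r)}\s(z_0,r)^{s_1}F\big].
\end{multline*}
Here $F$ is a function of $h^{z_0,r}|_{B_8}$. It is the product of the two normalized masses from~\eqref{eq-m-box} and of a variable whose $L^n$ norm is at most $C_n\vartheta^{-C_n}$ for every $n$. By Lemma~\ref{lem-hyper} and H\"older's inequality, $\|F\|_{q_2}\le C\vartheta^{-C}$ for some $q_2>1$. The power of $\vartheta$ does not depend on $\ep$.

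\medskip\noindent\textit{Step 3: conclusion.}
Every pair $x,x'\in\mathcal X_j$ with $r/16<|x-x'|\le r/2$ is covered by Step 2, after possibly exchanging $x$ and $x'$. For each $z_0$ there are $O(\vartheta^{-4})$ pairs $(z,z')$. By Lemma~\ref{lem-first} and~\eqref{eq-gap2}, if $\ep$ is small enough then level $j$ contributes $O(r^c)$ for some $c>0$, uniformly in $\zeta$.

Let $\nu$ be the restriction of $m$ to the intersection of $\mathcal X_{j_1}$, for large $j_1$, with a square of diameter at most $\rho_{j_1}/2$. Summing over $j\geq j_1$ and applying Fatou's lemma gives
\[
\liminf_{\zeta\to0}\frac1\zeta\iint\one_{\{|u(x)-u(x')|\le\zeta\}}K\,d\nu\,d\nu<\infty\quad\text{a.s.}
\]
The kernel $K$ is bounded below, so $u_*\nu$ has a density in $L^2$. Hence $\nu=\int\nu_r\,dr$, where for a.e.\ $r$ the measure $\nu_r$ is the weak limit of $(2\zeta)^{-1}\nu|_{\{|u-r|<\zeta\}}$. By lower semicontinuity and Fatou's lemma, $\int(\iint K\,d\nu_r\,d\nu_r)\,dr<\infty$. Countably many such measures $\nu$ exhaust $m$.
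\end{proof}

\subsection{Full support}

Let $\wt u=D(2,\cdot\,;B_3)$. By Proposition~\ref{prop-ac}, the image under $\wt u$ of $\m|_{N(2,B_3)\cap B_1}$ has a density. Let $\Theta$ be the Lebesgue measure of the set where this density is positive. It is determined by $h|_{B_3}$.

\begin{lem}\label{lem-theta}
For each $\ep>0$, the event $\{\ell\le\ep,\ \Theta>0\}$ has positive probability.
\end{lem}
\begin{proof}
By Lemma~\ref{lem-net}(vi), there are $z\in B_{1/2}$ and $a>0$ such that, with positive probability, $(2,B_3)$ has slack in the coordinates $(z,\rho)$, where $\rho=1/100$. Given this, with positive probability $\m(\N^{z,\rho})>0$ and $\ell\le a'/2$ holds for $h^{z,\rho}$; this is as in Step 1 of the proof of Proposition~\ref{prop-compare}.

By Proposition~\ref{prop-surgery}(a), $\Theta>0$ then holds for one of the fields $h+f_i^{z,\rho}$. By~\eqref{eq-CM}, $\Theta>0$ with positive probability. To make $\ell$ small, subtract a bump function which equals a large constant on $B_3$.
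\end{proof}

\begin{prop}\label{prop-support}
Let $U=\C$. Almost surely, for a.e.\ $r$, the support of $L_r$ is $N(p,\C)\cap\{u=r\}$.
\end{prop}
\begin{proof}
Fix $r_0>0$ and an open disk $V$ with $p\notin\ol V$. By Axioms III and IV we may assume $V\subset B_{1/2}$. It suffices to show that the set
\[
\mathcal A=\{r\le r_0:\ N(p,\C)\cap\{u=r\}\cap V\ne\emptyset,\ L_r(V)=0\}
\]
is a.s.\ Lebesgue null. The idea is that surgery turns a radius in $\mathcal A$ into one for which $L_r|_V$ is nearly an atom.

\medskip\noindent\textit{Step 1: a good event.}
Choose $a$ as in the proof of Proposition~\ref{prop-compare}, and put
\[
X=\one_{\{\ell\le a'/2\}}(\Theta/J-\ep)_+\,\varpi,\qquad Y=\E\big[X\,\big|\,h|_{\C\setminus\ol{B_4}}\big].
\]
By Lemma~\ref{lem-theta}, $Y$ increases to an a.s.\ positive limit as $\ep\downarrow0$. So we can fix $\ep$ and $A$ such that Lemma~\ref{lem-good} applies to
\[
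G=\{D(\bdy B_4,\bdy B_5)>a,\ \Lambda\le A,\ Y\ge1/A\}.
\]

\medskip\noindent\textit{Step 2: one disk.}
Let $\rho=\rho_k$, and let $z\in\Z_k$ satisfy $B_{8\rho}(z)\subset V$. Write $\s=\s(z,\rho)$, and let $\tau$ be the minimum of $u$ on $\ol{B_{5\rho}(z)}$. Let $I=[\tau,\tau+a'(h^{z,\rho})\s]$. Let $S_z$ be the event that $(p,\C)$ has slack in the coordinates $(z,\rho)$, that $\tau\le r_0$ and $\s\le1$, and that
\[
\Leb\{r\in I:L_r(V\setminus\ol{B_{6\rho}(z)})>0\}\le\ep\s .
\]
This event is determined by $h$ outside $\ol{B_{4\rho}(z)}$. Define
\[
C_z(h)=\Leb\{r\le r_0+a:\ L_r(B_\rho(z))>0,\ L_r(V\setminus\ol{B_{6\rho}(z)})=0\}.
\]

Suppose $S_z$ occurs and $X(h^{z,\rho})>0$. Apply Proposition~\ref{prop-surgery} to $h^{z,\rho}$ with $\wt p=2$; below, $\Theta$ and $J$ refer to this field. By (a) and (b), there is $i\le J$ such that, for the field $h+f_i^{z,\rho}$, we have $L_r(B_\rho(z))>0$ on a subset of $I$ of measure at least $\s\Theta/J$. By (c), for a.e.\ $r\in I$ the shift does not increase $L_r(V\setminus\ol{B_{6\rho}(z)})$. Hence $C_z(h+f_i^{z,\rho})\ge\s(\Theta/J-\ep)$. Let $G_z$ be the event $G$ for $h^{z,\rho}$. By~\eqref{eq-undo},
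\begin{equation}\label{eq-atom}
\E[\one_{G_z\cap S_z}\s]\le A\,\E[\one_{S_z}\s X(h^{z,\rho})]\le A\,\E[C_z(h)].
\end{equation}

A given $r$ is counted in $C_z(h)$ for boundedly many $z\in\Z_k$. It is counted only if $L_r|_V$ is non-zero and is carried by a set of diameter at most $12\rho_k$. Since $L_r$ has no atoms, bounded convergence gives
\begin{equation}\label{eq-null}
\sum_z\E[C_z(h)]\to0\qquad\text{as }k\to\infty .
\end{equation}

\medskip\noindent\textit{Step 3: summing over disks.}
Let $r\in\mathcal A$ be a Lebesgue density point of $\{r':L_{r'}(V)=0\}$. Let $x\in V$ be a point of the net with $u(x)=r$. Suppose $k$ is large, $x\in B_{\rho_k}(z)$, and $G_z$ occurs. Then $(p,\C)$ has slack at $(z,\rho_k)$, and $r\in[\tau,\tau+A\s]$ by Lemma~\ref{lem-net}(iv). Since $\s\to0$ uniformly in $z$, the density property shows that $S_z$ occurs.

By Lemma~\ref{lem-good}, this happens for at least $n/2$ values of $k\in(n,2n]$. Integrating over $r$ and applying Fatou's lemma gives
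\[
\Leb(\mathcal A)\le\liminf_{n\to\infty}\frac2n\sum_{k=n+1}^{2n}\sum_z\one_{G_z\cap S_z}\,A\,\s(z,\rho_k).
\]
The right side has expectation zero, by Fatou's lemma, \eqref{eq-atom} and~\eqref{eq-null}.
\end{proof}

\subsection{Proof of Theorems~\ref{thm-slices} and~\ref{thm-length}}

Take $U=\C$. The measure $m$ is finite on $\{r_1\le u\le r_2\}$ for $0<r_1<r_2$. So Proposition~\ref{prop-ac} and Lebesgue differentiation show that, for a.e.\ $r$, the measure $L_r$ is finite and is the weak limit of $(2\delta)^{-1}m|_{\{|u-r|<\delta\}}$. Countable sets of radii carry no mass, so by Lemma~\ref{lem-net}(v) this is the limit~\eqref{eq-length}. By Proposition~\ref{prop-support}, the support of $L_r$ is $\bdy\B_r^\bullet(p)$.

In particular, for a.e.\ $r$ every arc has positive $L_r$-measure. Apply the energy statement of Proposition~\ref{prop-ac} with $(s,t)=(\Delta,0)$ and with $(s,t)=(1,\Psi(1))$, and let $\beta\to0$. This shows that every arc has $D$-dimension at least $\Delta-1$ and Euclidean dimension at least $\Psi(1)$.

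For the upper bound on the $D$-dimension, recall Eilenberg's inequality~\cite[2.10.25]{Fed}. For the $1$-Lipschitz function $u$ and $\alpha>1$, it says that if a set has zero $\alpha$-dimensional Hausdorff measure, then its intersection with $\{u=r\}$ has zero $(\alpha-1)$-dimensional Hausdorff measure for a.e.\ $r$. Together with Lemma~\ref{lem-pressure}, this shows that a.e.\ slice has $D$-dimension at most $\Delta-1$. Together with the lower bound for slices, it shows that the net has dimension exactly $\Delta$.

For the Euclidean upper bound, we may again assume $p\notin\ol{B_8}$ and work in $B_{1/2}$. By Lemma~\ref{lem-net}(iv), the set of $r$ for which $\bdy\B^\bullet_r(p)$ meets $B_{\rho_k}(z)$ has measure at most $\one_{E(z,\rho_k)}\s(z,\rho_k)\Lambda(h^{z,\rho_k})$. Let $n_k(r)$ be the number of such disks with $z\in\Z_k$ which meet $\bdy\B_r^\bullet(p)\cap B_{1/2}$. Lemma~\ref{lem-first} gives
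\[
\E\int n_k(r)\,dr\le C\rho_k^{-\Psi(1)-\beta}.
\]
Hence a.s., for a.e.\ $r$, we have $n_k(r)\le\rho_k^{-\Psi(1)-2\beta}$ for all large $k$. Letting $\beta\to0$ completes the proof of Theorem~\ref{thm-slices}. Theorem~\ref{thm-length} is the case $s=\Delta$, and the scaling of $L_r$ follows from Axiom~III and~\eqref{eq-length}. \qed

\section{Open problems}\label{sec-open}

Theorem~\ref{thm-slices} expresses both dimensions in~\cite[Problem 7.3]{GM} through $\Psi$, but it does not evaluate them.

\begin{prob}
Compute $\Delta$ and $\Psi(1)$.
\end{prob}

For $\gamma=\sqrt{8/3}$ the outer boundary has $D$-dimension $2$~\cite{MSb}, so $\Delta=3$. We expect that $L_r$ is then a constant multiple of the Brownian boundary length. By Theorem~\ref{thm-main}, it would suffice to realize that length through a net measure. We have not carried this out.

\begin{prob}
Does $r\mapsto L_r(\C)$ have a right-continuous version with only downward jumps, as it does for the Brownian map?
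\end{prob}

Our construction averages over scales.

\begin{prob}
Is $a(\rho,s)\asymp\rho^{-\Psi(s)}$? Is $L_r$ a Minkowski content of $\bdy\B_r^\bullet(p)$?
\end{prob}

\begin{prob}
For a random planar map model which converges to $\gamma$-LQG, show that the rescaled perimeters of filled graph distance balls converge to $L_r(\C)$.
\end{prob}

\end{document}
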